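\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\area}{{\rm Area}}
\newcommand{\tB}{\widetilde B}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A converse to Pleijel's theorem]{A converse to Pleijel's nodal domain theorem \\ for generic convex membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the bounds of Courant and Pleijel have the right order of growth for a generic smooth convex planar domain, with either Dirichlet or Neumann boundary conditions: along a subsequence, the $k$-th eigenfunction has more than $0.275\,k$ nodal domains. This is deduced from a universality theorem, which says that in the interior of a generic convex domain a subsequence of eigenfunctions reproduces any polynomially bounded family of solutions of the Helmholtz equation given in advance. The proof makes a whispering gallery mode radiate the required wave by means of a very small corrugation of the boundary.
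\end{abstract}
\maketitle

\section{Introduction}
Consider a bounded domain $\Omega\subset\mathbb R^2$ with smooth boundary. Denote by $\lambda_1<\lambda_2\le\dots$ its Dirichlet or Neumann eigenvalues, by $\phi_1,\phi_2,\dots$ a real orthonormal basis with $-\Delta\phi_k=\lambda_k\phi_k$, and by $n_k$ the number of nodal domains of $\phi_k$. Courant's theorem gives $n_k\le k$, and in fact
\begin{equation}\label{pleijel}
\limsup_{k\to\infty}\frac{n_k}{k}\le\frac4{j_1^2}=0.691\ldots,
\end{equation}
where $j_1$ is the first zero of $J_0$. For fixed membranes this is due to Pleijel \cite{Pl}. For free membranes it was proved by Polterovich \cite{Po} when the boundary is piecewise analytic, and by L\'ena \cite{Le} when it is $C^{1,1}$. The constant has since been lowered \cite{Bo1,Hon}, and the value $2/\pi$ is conjectured in \cite{Po}.

Much less is known in the opposite direction. It is an open problem whether the left hand side of \eqref{pleijel} is always positive, see \cite[section 6.1]{BHH}. Positivity is predicted in the physics literature \cite{BGS,BS}. It holds for rectangles and disks \cite{Bob}, and nodal counts of order $k$ are known for random spherical harmonics \cite{NS} and for certain toral eigenfunctions \cite{Bo2}. All these results use explicit formulas for the eigenfunctions. Where there are no such formulas, the published lower bounds that we know of require ergodicity or arithmetic structure and are far from linear in $k$, see \cite{GRS,JZ,Hez}.

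In this paper we prove the linear lower bound for a generic convex domain. Let $\mathcal K$ be the space of bounded convex planar domains whose boundary is smooth and has positive curvature, with the $C^\infty$ topology. Support functions identify $\mathcal K$ with an open subset of $C^\infty(S^1)$, so it is a Baire space. A subset is {\it residual} if it contains a countable intersection of open dense sets.

\begin{theorem}\label{main}
There is a residual set of domains $\Omega\in\mathcal K$ for which, with either Dirichlet or Neumann boundary conditions,
$$
\limsup_{k\to\infty}\frac{n_k}{k}\ge\frac{\sqrt3}{2\pi}=0.2756\ldots
$$
Moreover, every point of the interval $[0,\sqrt3/(2\pi)]$ is a limit point of the sequence $n_k/k$.
\end{theorem}

The nodal domains are obtained by prescribing the eigenfunctions themselves. We call a family $(w_\kappa)_{\kappa\ge1}$ of real functions on $\mathbb R^2$ {\it admissible} if $(\Delta+\kappa^2)w_\kappa=0$, the map $(\kappa,x)\mapsto w_\kappa(x)$ is continuous, and on each bounded set $|w_\kappa|\le C\kappa^C$ for some $C$. An example is $w_\kappa(x)=F(\kappa x)$, where $F$ is any solution of $\Delta F+F=0$ of polynomial growth.

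\begin{theorem}\label{univ}
For every admissible family $(w_\kappa)$ there is a residual set of domains $\Omega\in\mathcal K$ with the following property. For each of the two boundary conditions, $\Omega$ has simple eigenvalues $\kappa_j^2\to\infty$ and corresponding eigenfunctions $\psi_j$ (not normalized in $L^2$) such that
$$
\sup_{K}|\psi_j-w_{\kappa_j}|=O(\kappa_j^{-M})
$$
for every compact $K\subset\Omega$ and every $M$.
\end{theorem}

The closest earlier statement known to us is the inverse localization theorem of Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT}. They use the large multiplicities of spheres and flat tori to approximate a given solution on a ball of radius comparable to the wavelength. In Theorem \ref{univ} the eigenvalues are simple and the approximation holds throughout the interior.

The proof starts from the classical whispering gallery quasimodes \cite{BB,La}, which are large along the whole boundary and negligible inside. A corrugation of the boundary of height about $\kappa^{-N}$ scatters a small part of such a wave into the interior, as a grating coupler does in optics. We choose the corrugation so that the scattered wave is $\kappa^{-N}w_\kappa$, which then dominates in the interior. A quasimode need not be close to any eigenfunction \cite{Ar}, so we use a second, much smaller, change of the boundary to make it exact. A third change makes the eigenvalue simple.

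\section{Proof of Theorem \ref{univ}}
Fix $\Omega\in\mathcal K$ and one of the boundary conditions. Let $\nu$ be the outer normal. In the Dirichlet case put $BU=U|_{\partial\Omega}$ and $\tB U=\partial_\nu U$. In the Neumann case interchange the two definitions. For $V,\psi\in H^2(\Omega)$ with $B\psi=0$, Green's formula reads
\begin{equation}\label{green}
\int_\Omega\big(\psi(\Delta+\kappa^2)V-V(\Delta+\kappa^2)\psi\big)
=\pm\int_{\partial\Omega}BV\,\tB\psi,
\end{equation}
with the plus sign in the Neumann case.

Near $\partial\Omega$ we use the arclength $s$ and the distance $y$ to the boundary. A prime denotes $\partial_s$. If $\gamma(s)>0$ is the curvature and $J=1-\gamma y$, then
$$
\Delta=\partial_y^2-\gamma J^{-1}\partial_y+(J^{-1}\partial_s)^2 .
$$
Fix a compact set $K\subset\Omega$ and a cutoff $\chi(y)$, equal to $1$ near $y=0$ and supported in a thin collar disjoint from $K$.

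\subsection*{Moving the boundary}
Fix an integer $r\ge4$. For small $\rho\in H^r(\partial\Omega)$ put
$$
\Phi_\rho(x)=x+\rho(s)\chi(y)\nu(s),\qquad \Omega_\rho=\Phi_\rho(\Omega),\qquad X_\rho=-\rho\chi\,\partial_y .
$$
Let $P(\rho)$ be the pull-back by $\Phi_\rho$ of the pair $(\Delta+\kappa^2,B)$ on $\Omega_\rho$. It is a bounded operator
$$
P(\rho):H^2(\Omega)\to Y=L^2(\Omega)\times H^\sigma(\partial\Omega),
$$
where $\sigma=3/2$ in the Dirichlet case and $\sigma=1/2$ in the Neumann case. It depends smoothly on $\rho$, and $P(\rho)-P(0)$ does not depend on $\kappa$. Denote its derivative at $0$ by $\dot P[\rho]$.

For a function $b$ on $\partial\Omega$ define
$$
\begin{array}{lll}
D_b\rho=b\rho, & \beta(b,g)=bg & \text{(Dirichlet)},\\[2pt]
D_b\rho=-(b'\rho)'-\kappa^2b\rho, & \beta(b,g)=b'g'-\kappa^2bg & \text{(Neumann)}.
\end{array}
$$
In both cases $\int_{\partial\Omega}g\,D_b\rho=\int_{\partial\Omega}\rho\,\beta(b,g)$.

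Let $U\in C^\infty(\overline\Omega)$ satisfy $BU=0$, and put $f=(\Delta+\kappa^2)U$ and $b=\tB U$. Extend $U$ smoothly and differentiate $P(t\rho)(U\circ\Phi_{t\rho})$ at $t=0$. This gives Hadamard's formula (cf.\ \cite{He})
\begin{equation}\label{hadamard}
\dot P[\rho]U+P(0)X_\rho U=(X_\rho f,\ D_b\rho+\iota\rho f),
\end{equation}
where $\iota=0$ in the Dirichlet case and $\iota=1$ in the Neumann case. Indeed, in the latter case the boundary term is $\rho\,\partial_y^2U-\rho'b'$, and $\partial_y^2U=f-\kappa^2b-b''$ on $\partial\Omega$.

\subsection*{Whispering gallery quasimodes}
Until the end of the proof of Proposition \ref{exact} we assume that $\partial\Omega$ has length $2\pi$, which is achieved by rescaling both $\Omega$ and the family $(w_\kappa)$. A sequence of smooth functions on $\overline\Omega$ or $\partial\Omega$, indexed by a large integer $n$, is {\it tempered} if each of its $C^j$ norms is $O(n^{C_j})$ for some $C_j$. It is {\it negligible} if each of these norms is $O(n^{-M})$ for every $M$. By interpolation, a tempered sequence which is $O(n^{-M})$ for every $M$ in one Sobolev norm is negligible. We usually omit the index $n$.

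The next lemma is classical \cite{BB,La}. We include the proof because we need the form of the boundary values.

\begin{lemma}\label{gallery}
There are real numbers $\kappa=n+O(n^{1/3})$ and real tempered functions $u$ such that $Bu=0$, the function $(\Delta+\kappa^2)u$ is negligible on $\overline\Omega$, $u=0$ on $K$, and
$$
b:=\tB u=a(s)\cos n\theta(s).
$$
Here $a$ and $\theta-s$ are periodic, and as $n\to\infty$ they converge in $C^\infty$ to a positive function and to zero, respectively.
\end{lemma}

\begin{proof}
Put $\varepsilon=n^{-1/3}$ and $t=y/\varepsilon^2$. We look for formal series
$$
e^{i(ns+n^{1/3}\zeta(s))}\sum_{j\ge0}\varepsilon^ju_j(s,t),\qquad
\varepsilon^4\kappa^2=\varepsilon^{-2}+\sum_{j\ge0}\varepsilon^je_j .
$$
The $u_j$ are to be periodic in $s$ and Schwartz in $t\ge0$, and to satisfy the boundary condition at $t=0$. After conjugation by the exponential, $\varepsilon^4(\Delta+\kappa^2)$ becomes
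$$
Q_0+\varepsilon(2i\partial_s+e_1)+\sum_{j\ge2}\varepsilon^j(Q_j+e_j),\qquad
Q_0=\partial_t^2-2\gamma t-2\zeta'+e_0 ,
$$
where the $Q_j$ are differential operators with coefficients polynomial in $t$.

Let $\ell(s)$ be the lowest eigenvalue of $-\partial_t^2+2\gamma(s)t$ on the half-line, with the given boundary condition, and let $u_0(s,\cdot)$ be its positive normalized eigenfunction. It is a rescaled Airy function. Let $e_0$ be the mean of $\ell$, and choose a periodic $\zeta$ with $2\zeta'=e_0-\ell$. Then $Q_0u_0=0$, and $Q_0$ can be inverted on Schwartz functions orthogonal in $t$ to $u_0$.

Write $u_j=\alpha_j(s)u_0+u_j^\perp$. Since $\int u_0\,\partial_su_0\,dt=0$, the equation of order $\varepsilon$ is solvable for $u_1^\perp$ with $e_1=0$. For $j\ge1$, the equation of order $\varepsilon^{j+1}$ is solvable for $u_{j+1}^\perp$ exactly when $2i\alpha_j'+e_{j+1}$ equals a periodic function that is already known. We take $e_{j+1}$ to be the mean of that function and obtain a periodic $\alpha_j$.

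Now take asymptotic sums of both series, and multiply the first by $\chi(y)$. The result satisfies the boundary condition, solves the equation up to a negligible error, and has $L^2$ norm of order $\varepsilon$. By Green's formula $\operatorname{Im}\kappa^2$ is negligible, so we may take $\kappa$ real. The Cauchy data of $u_0$ at $t=0$ do not vanish. Hence, after multiplication by a real constant depending on $n$, the value of $\tB$ on our function is $ae^{in\theta}$ with $a$ and $\theta$ as stated. Let $u$ be the real part.
\end{proof}

\subsection*{The corrugation}
From now on $\kappa$, $u$ and $b$ are as in Lemma \ref{gallery}, and $w=w_\kappa$. The next lemma solves our problem to first order. Multiplication by $b$ shifts frequencies by $\pm n$. We use one shift to cancel the boundary data of $w$, and arrange that the other produces only frequencies too high to propagate into $\Omega$.

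\begin{lemma}\label{grating}
There are real tempered functions $\rho_1$ on $\partial\Omega$ and $v$ on $\overline\Omega$ such that $v=0$ on $K$, and both $(\Delta+\kappa^2)v$ and $D_b\rho_1+Bw+Bv$ are negligible.
\end{lemma}

\begin{proof}
Interior estimates give $\|Bw\|_{C^j}=O(n^{C+j})$ with $C$ independent of $j$. Hence the part of the Fourier series of $Bw$ with frequencies above $n^2$ is negligible. By linearity and by taking real parts, it suffices to prove the lemma with $Bw$ replaced by $e^{ims}$, allowing complex $\rho_1$ and $v$, with estimates uniform in $0\le m\le n^2$.

Write $b=b_++b_-$ with $b_\pm=\frac12ae^{\pm in\theta}$, and try
$$
\rho_1=h(s)e^{i(ms+n\theta)}.
$$
In the Dirichlet case, $h=-2/a$ gives $D_{b_-}\rho_1=-e^{ims}$. In the Neumann case,
\begin{align*}
D_{b_-}\rho_1&=-\tfrac12e^{ims}\big[(mn\theta'+\kappa^2)ah+ima'h+((a'-in\theta'a)h)'\big]\\
&=-\tfrac12\Lambda e^{ims}(p+n^{-1}R)h,\qquad\qquad \Lambda=mn+\kappa^2 .
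\end{align*}
The function $p$ and the coefficients of the first order operator $R$ are bounded in $C^\infty$, and $p$ is bounded below by a positive constant. Let $h$ be an asymptotic sum of the series $2\Lambda^{-1}\sum_j(-n^{-1}p^{-1}R)^jp^{-1}$. Then $\Lambda h$ is bounded in $C^\infty$, and $D_{b_-}\rho_1+e^{ims}$ is negligible.

In both cases the remaining term is
$$
D_{b_+}\rho_1=q(s)e^{i\mu\varphi(s)},\qquad \mu=m+2n,\quad \mu\varphi=ms+2n\theta,
$$
where $q$ is bounded in $C^\infty$ and $\varphi'\to1$ in $C^\infty$. Since $\kappa/\mu\le\frac12+o(1)$, the function $\omega=(\varphi'^2-\kappa^2/\mu^2)^{1/2}$ is real and at least $1/2$ for large $n$.

Put $t=\mu y$. After conjugation by $e^{i\mu\varphi}$, the operator $\mu^{-2}(\Delta+\kappa^2)$ has an expansion
$$
\partial_t^2-\omega(s)^2+\sum_{j\ge1}\mu^{-j}R_j .
$$
The coefficients of the $R_j$ are polynomials in $t$, and their coefficients in turn are uniformly bounded in $C^\infty$. In the class of polynomials in $t$ times $e^{-\omega t}$, the equation $(\partial_t^2-\omega^2)V=f$ can be solved with any prescribed value of $V$, or of $\partial_tV$, at $t=0$. Solving order by order and taking an asymptotic sum, we obtain
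$$
v\sim\chi(y)e^{i\mu\varphi}\sum_{j\ge0}\mu^{-j}v_j(s,\mu y),\qquad Bv=-qe^{i\mu\varphi},
$$
with $(\Delta+\kappa^2)v$ negligible. All estimates are uniform in $m$, because $2n\le\mu\le n^2+2n$.
\end{proof}

\subsection*{From quasimodes to eigenfunctions}
We look for zeros of the map $\mathcal F(\rho,U)=P(\rho)U$ near the point $(0,u)$ of $Z=H^r(\partial\Omega)\times H^2(\Omega)$. Its derivative at that point is
$$
L(\rho,V)=\dot P[\rho]u+P(0)V .
$$
We have no lower bound for the distance from $\kappa^2$ to the spectrum of $\Omega$, or for the gaps between nearby eigenvalues. The freedom to move the boundary makes such bounds unnecessary.

\begin{lemma}\label{inverse}
There is $C$ such that, for large $n$, the operator $L:Z\to Y$ has a linear right inverse $S$ with $\|S\|\le n^C$. The first component of $S$ takes values in a finite-dimensional space of smooth functions.
\end{lemma}

\begin{proof}
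For $0<\eta\le1$ let $E_\eta$ be the span of the eigenfunctions of $\Omega$ with $|\lambda_k-\kappa^2|\le\eta$. We claim that, for some $C$ and all large $n$,
\begin{equation}\label{observe}
\|\psi\|_{L^2(\Omega)}\le n^C\|\beta(b,\tB\psi)\|_{H^{-r}(\partial\Omega)},\qquad\psi\in E_1 .
\end{equation}
By elliptic regularity, unit vectors of $E_1$ are tempered. So if the claim fails, then along a subsequence there are unit vectors $\psi\in E_1$ for which $\beta(b,g)$ is negligible, where $g=\tB\psi$.

We first show that $g$ is then negligible. In the Dirichlet case, every boundary point is within $O(n^{-M})$ of a point where $|b|\ge n^{-M}$. As $bg$ is negligible and $g'$ is tempered, $g=O(n^{C-M})$ for every $M$. In the Neumann case, integration by parts gives
$$
-\int_{\partial\Omega}bg\,\beta(b,g)=\int_{\partial\Omega}\Big(\tfrac12(bb')'+\kappa^2b^2\Big)g^2
=n^2\int_{\partial\Omega}\Big(\tfrac12a^2+o(1)\Big)g^2,
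$$
and the conclusion is the same.

Thus both Cauchy data of $\psi$ are negligible. We now use Rellich's commutator argument (cf.\ \cite{HT}). The function $f=(\Delta+\kappa^2)\psi$ lies in $E_1$ and has norm at most $1$, so $\nabla f$ and $\nabla\psi$ are $O(n)$ in $L^2$. Also
$$
(\Delta+\kappa^2)(x\cdot\nabla\psi)=x\cdot\nabla f+2\Delta\psi .
$$
Formula \eqref{green} with $V=x\cdot\nabla\psi$ gives $\int\psi\Delta\psi=O(n)$. But this integral equals $-\kappa^2+O(1)$. The contradiction proves \eqref{observe}.

Consider the map which sends $\rho\in H^r$ to the functional $\psi\mapsto\int_{\partial\Omega}\tB\psi\,D_b\rho$ on $E_\eta$. By \eqref{observe} and duality it is onto $E_\eta^*$, and its right inverse of least norm has norm at most $n^C$, whatever $\eta$ is. This inverse takes values in the finite-dimensional space $(1-\partial_s^2)^{-r}\beta(b,\tB E_\eta)$ of smooth functions.

Next we invert
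$$
L_0(\rho,V)=\big((\Delta+\kappa^2)V,\ BV+D_b\rho\big).
$$
Since $B:H^2\to H^\sigma$ has a bounded right inverse, it is enough to treat data of the form $(f,0)$. Use the inverse just constructed to choose $\rho$ with
$$
\pm\int_{\partial\Omega}(-D_b\rho)\,\tB\psi=\int_\Omega f\psi,\qquad\psi\in E_\eta,
$$
the sign being that of \eqref{green}. Then choose $V_0$, linearly in $f$, with $BV_0=-D_b\rho$ and $\|V_0\|_{H^2}\le n^{C_1}\|f\|$. Here $C_1$ does not depend on $\eta$, so we may set $\eta=\frac12n^{-C_1}$.

Put $f_1=f-(\Delta+\kappa^2)V_0$. By \eqref{green}, $\int f_1\psi=-\int V_0(\Delta+\kappa^2)\psi$ for $\psi\in E_\eta$. So the projection $\Pi f_1$ of $f_1$ to $E_\eta$ satisfies
$$
\|\Pi f_1\|\le\eta\|V_0\|\le\tfrac12\|f\| .
$$
By the spectral theorem and elliptic regularity, the problem $(\Delta+\kappa^2)V_1=f_1-\Pi f_1$, $BV_1=0$ has a solution orthogonal to $E_\eta$, with $\|V_1\|_{H^2}=O(n^2\eta^{-1}\|f_1\|)$. Now $L_0(\rho,V_0+V_1)=(f-\Pi f_1,0)$. Summing a geometric series gives a right inverse of $L_0$ with polynomially bounded norm.

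Finally, by \eqref{hadamard}, the operator $(\rho,V)\mapsto L(\rho,V+X_\rho u)$ differs from $L_0$ by an operator of norm $O(n^{-M})$ for every $M$. Another geometric series gives $S$. Neither series enlarges the range of the first component.
\end{proof}

\begin{proposition}\label{exact}
For every $M$ and all large $n$ there are a smooth function $\rho$ with $\|\rho\|_{H^r}\le n^{-M}$ and an eigenfunction $\psi$ of $\Omega_\rho$, with eigenvalue $\kappa^2$, such that $|\psi-w_\kappa|\le n^{-M}$ on $K$.
\end{proposition}

\begin{proof}
Put $z_0=(0,u)$ and $z_1=(\rho_1,\ w+v+X_{\rho_1}u)$. By Lemmas \ref{gallery} and \ref{grating} and formula \eqref{hadamard}, both $\mathcal F(z_0)$ and $Lz_1$ are negligible. Choose $C$ such that, for large $n$,
$$
\|S\|\le n^C,\qquad\|z_1\|\le n^C,\qquad\|d\mathcal F(z)-L\|\le n^C\|z-z_0\|,
$$
the last inequality holding in a ball of fixed radius about $z_0$. Let $\delta=n^{-N}$ with $N=4C+M+1$. Taylor's formula gives $\|\mathcal F(z_0+\delta z_1)\|\le\delta^2n^{3C}$ for large $n$.

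On the ball $\|\xi\|\le2\delta^2n^{3C}$ of $Y$, the map
$$
\xi\mapsto\xi-\mathcal F(z_0+\delta z_1+S\xi)
$$
has derivative $(L-d\mathcal F)S$, of norm at most $2\delta n^{3C}\le\frac12$. It is therefore a contraction of this ball into itself. Its fixed point gives a zero
$$
(\rho,U)=z_0+\delta z_1+O(\delta^2n^{4C})
$$
of $\mathcal F$. The function $\rho$ is smooth by Lemma \ref{inverse}, and $\|\rho\|_{H^r}=O(\delta n^C)$. Also $U\ne0$, because $\tB U$ is close to $b$. Thus $\psi=\delta^{-1}U\circ\Phi_\rho^{-1}$ is an eigenfunction of $\Omega_\rho$.

On $K$ the map $\Phi_\rho$ is the identity, and $u$, $v$ and $X_{\rho_1}u$ vanish. As $H^2\subset C^0$, we get $\psi=w+O(\delta n^{4C})$ on $K$.
\end{proof}

\subsection*{Making the eigenvalue simple}
Eigenvalues of a generic domain are simple \cite{Uh,He}. We need more, namely to split an eigenvalue without losing a chosen eigenfunction. The dimension count below is Hopf's argument on nonsingular symmetric bilinear maps \cite{Ho}.

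\begin{lemma}\label{simple}
Let $\phi$ be an eigenfunction of a domain $\Omega\in\mathcal K$, with eigenvalue $\kappa^2>0$, and let $K\subset\Omega$ be compact. There are domains arbitrarily close to $\Omega$ in $\mathcal K$ for which $\kappa^2$ is a simple eigenvalue, with an eigenfunction arbitrarily close to $\phi$ uniformly on $K$.
\end{lemma}

\begin{proof}
Let $E=\ker P(0)$ have dimension $d\ge2$. It suffices to lower $d$ by an arbitrarily small change of $\Omega$ and $\phi$, and then to repeat the argument. For $\psi_1,\psi_2\in E$ write $[\psi_1,\psi_2]=\beta(g_1,g_2)$, where $g_i=\tB\psi_i$.

If $\psi_1,\psi_2\ne0$, then $[\psi_1,\psi_2]\not\equiv0$. Indeed, by unique continuation neither $g_i$ vanishes on an arc, so $g_1g_2\not\equiv0$. This settles the Dirichlet case. In the Neumann case, at a maximum of $|g_1g_2|$ we have $g_1'g_2=-g_1g_2'$, and so at that point
$$
g_1g_2\,\beta(g_1,g_2)=-(g_1'g_2)^2-\kappa^2(g_1g_2)^2<0 .
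$$

Let $W$ be the span of all the functions $[\psi_1,\psi_2]$. We claim that $\dim W>d$. Rellich's identity
$$
\int_{\partial\Omega}(x\cdot\nu)[\psi,\psi]=\mp2\kappa^2\int_\Omega\psi^2
$$
shows that $\psi\mapsto[\psi,\psi]$ maps the unit sphere of $E$ into an affine hyperplane of $W$. The induced map of $\mathbb{RP}^{d-1}$ is injective, because $[\psi_1,\psi_1]-[\psi_2,\psi_2]=[\psi_1-\psi_2,\psi_1+\psi_2]$. A closed manifold of dimension $d-1\ge1$ does not embed in $\mathbb R^{d-1}$, and the claim follows.

The subspace $[\phi,E]\subset W$ has dimension exactly $d$. Hence there is a smooth function $\rho_*$ which is orthogonal in $L^2(\partial\Omega)$ to $[\phi,E]$, but not to $W$.

The operator $P(0)$ is Fredholm, and \eqref{green} identifies its cokernel with $E^*$. For $\psi\in E$, formula \eqref{hadamard} shows that the class of $\dot P[\rho]\psi$ in the cokernel is, up to sign, the functional $\int_{\partial\Omega}\rho\,[\psi,\cdot\,]$. Consequently $d\mathcal F(0,\phi)$ is onto. It remains onto when $\rho$ is restricted to a suitable finite-dimensional space of smooth functions containing $\rho_*$, and its kernel contains a vector with first component $\rho_*$. The implicit function theorem gives a curve $(\rho(t),U(t))$ of zeros of $\mathcal F$, with $\rho(t)$ in that space, $\rho(t)=t\rho_*+o(t)$ and $U(0)=\phi$.

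For small $t$ we have $\dim\ker P(\rho(t))\le d$. Suppose that equality holds along a sequence $t\to0$, $t\ne0$. Then these kernels converge to $E$, so every $\psi\in E$ is a limit of vectors $\psi_t\in\ker P(\rho(t))$. From
$$
P(0)\psi_t=-t\dot P[\rho_*]\psi+o(t)
$$
we see that $\dot P[\rho_*]\psi$ lies in the range of $P(0)$, which is closed. This says that $\rho_*$ is orthogonal to $W$, a contradiction. So the multiplicity is less than $d$ for all small $t\ne0$.
\end{proof}

\subsection*{End of the proof}
For $\varepsilon>0$ put
$$
K_\varepsilon(\Omega)=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\varepsilon\}.
$$
Let $G_j$ be the set of $\Omega\in\mathcal K$ having a simple eigenvalue $\kappa^2$, with $\kappa>j$, and a corresponding eigenfunction $\psi$ such that $|\psi-w_\kappa|<\kappa^{-j}$ on $K_{1/j}(\Omega)$.

The set $G_j$ is open, since simple eigenvalues and their eigenfunctions depend continuously on the domain, and $w_\kappa$ depends continuously on $\kappa$. It is dense by Proposition \ref{exact}, applied with $K=K_{1/(2j)}(\Omega)$, $M=j+1$ and arbitrary $r$, followed by Lemma \ref{simple}. The intersection of the sets $G_j$ over all $j$ and both boundary conditions is the required residual set. \qed

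\section{Proof of Theorem \ref{main}}
We first recall that, for either boundary condition, a nodal domain $D$ of an eigenfunction $\psi$ with eigenvalue $\kappa^2\ge1$ satisfies
\begin{equation}\label{areabound}
\area(D)\ge c(\Omega)\,\kappa^{-2}.
\end{equation}
Indeed, $f=\psi\mathbf 1_D$ belongs to $H^1(\Omega)$ and $\|\nabla f\|_2=\kappa\|f\|_2$. By the H\"older and Gagliardo--Nirenberg inequalities,
$$
\|f\|_2^2\le\area(D)^{1/2}\|f\|_4^2\le C\area(D)^{1/2}\kappa\|f\|_2^2 .
$$

Let $\omega_1,\omega_2$ be unit vectors at an angle of $2\pi/3$, so that $\omega_1+\omega_2$ is also a unit vector. Put $\alpha_i=\omega_i\cdot x$ and consider the hexagonal wave
$$
H(x)=\cos\alpha_1+\cos\alpha_2+\cos(\alpha_1+\alpha_2),\qquad\Delta H+H=0 .
$$
The lines $\alpha_i\in\pi+2\pi\mathbb Z$ cut the plane into cells of area $8\pi^2/\sqrt3$, and $H=-1$ on these lines. The critical values of $H$ are $3$, $-1$ and $-3/2$. The value $3$ is taken only at the centres of the cells, which are nondegenerate maxima. So the zero set of $H$ in each cell is a single regular closed curve, and this remains true after a $C^1$-small perturbation.

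The family $H(\kappa x)$ already gives the lower bound in Theorem \ref{main}. To get all the limit points we erase the ovals in a part of the domain. For rational $p<q<R$ choose a real function $A\in C_c^\infty(\mathbb R)$ with $A=0$ on $(-\infty,p]$ and $A=10$ on $[q,R]$. Write $A(t)=\int\widehat A(\eta)e^{i\eta t}d\eta$ and put
$$
w_\kappa(x)=H(\kappa x)+\operatorname{Re}\int_{-\kappa}^{\kappa}\widehat A(\eta)\,
e^{i(\sqrt{\kappa^2-\eta^2}\,x_1+\eta x_2)}\,d\eta .
$$
These are countably many admissible families. Let $\Omega$ lie in the intersection of the corresponding residual sets. Fix $p<q$, take $R$ so large that $\Omega\subset\{x_2<R\}$, and let $\psi=\psi_j$ and $\kappa=\kappa_j$ be given by Theorem \ref{univ}. The eigenvalue is simple, so $\psi_j$ is a multiple of some $\phi_{k_j}$.

Fix a small $\varepsilon>0$. On the convex set $K_{\varepsilon/2}=K_{\varepsilon/2}(\Omega)$ we have
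\begin{equation}\label{shape}
\psi(x)=H(\kappa x)+A(x_2)\cos\kappa x_1+o(1),
\end{equation}
and the gradient of the error is $o(\kappa)$. For $w_\kappa$ this follows from its definition, and for $\psi-w_\kappa$ from interior estimates. We divide the nodal domains of $\psi$ into three groups.

Consider first the cells of $H(\kappa x)$ that meet $K_\varepsilon\cap\{x_2\le p-\varepsilon\}$. By \eqref{shape}, for large $j$ the nodal set in each of them is one closed curve, and $\psi<0$ on the union of their boundaries, which is connected. So the number of nodal domains meeting these cells differs from the number of cells by at most one. It equals
$$
\frac{\sqrt3\,\kappa^2}{8\pi^2}\Big(\area(\Omega\cap\{x_2<p\})+O(\varepsilon)+o(1)\Big).
$$

Next consider $K_{\varepsilon/2}\cap\{x_2\ge q\}$, where $A=10$. The lines $\kappa x_1\in\pi\mathbb Z$ meet this set in $O(\kappa)$ segments, on which $\psi$ does not vanish because $|H|\le3$. At a zero of $\psi$ in this set we have $|\cos\kappa x_1|\le0.31$, hence $|\sin\kappa x_1|\ge0.95$. Since $|\nabla H|\le3$, the derivative $\partial_1\psi$ has there the sign of $-\sin\kappa x_1$. So $\psi$ has just one zero on each horizontal segment in this set joining two consecutive lines. It follows that every nodal domain meeting $K_\varepsilon\cap\{x_2\ge q\}$ contains one of the vertical segments, and there are $O(\kappa)$ such domains.

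All the other nodal domains lie in a set of area $O(\varepsilon+q-p)$. By \eqref{areabound}, their number is $O((\varepsilon+q-p)\kappa^2)$, with a constant depending only on $\Omega$.

By Weyl's law, $k_j\sim\kappa_j^2\area(\Omega)/(4\pi)$. Let $j\to\infty$ and then $\varepsilon\to0$. We find that every limit point of the bounded sequence $n_{k_j}/k_j$ is within $O(q-p)$ of
$$
\frac{\sqrt3}{2\pi}\cdot\frac{\area(\Omega\cap\{x_2<p\})}{\area(\Omega)} .
$$
As $p$ runs over the rationals, these numbers are dense in $[0,\sqrt3/(2\pi)]$. Since $q-p$ can be arbitrarily small and the set of limit points of $n_k/k$ is closed, this set contains the whole interval. \qed

\begin{remark}
Theorem \ref{univ} applies equally to other features of eigenfunctions. A finite sum $F$ of plane waves with $\Delta F+F=0$ is almost periodic. Hence, for a generic convex domain, any compact piece of its nodal portrait that is stable under $C^1$-small perturbations is repeated at least $ck$ times in infinitely many $\phi_k$. One may also take for $F$ almost any sample of Berry's random plane wave, since such a sample has polynomial growth.
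\end{remark}

\begin{remark}
Theorem \ref{main} does not decide whether the upper limit of $n_k/k$ is positive for {\it every} domain, and we do not claim that $\sqrt3/(2\pi)$ is the best constant. The eigenfunctions constructed here are concentrated in $L^2$ near the boundary and may form a very sparse subsequence. The theorem therefore says nothing about the typical value of $n_k/k$, for which \cite{BS} predicts about $0.06$ in the chaotic case. Convexity is needed in an essential way only in Lemma \ref{gallery}. In higher dimensions the main missing ingredient is a quasimode concentrated near the boundary and not too small on any part of it.
\end{remark}

\begin{thebibliography}{BHH}

\bibitem[Ar]{Ar} V. I. Arnold, {\it Modes and quasimodes}, Funct. Anal. Appl. 6 (1972).

\bibitem[BB]{BB} V. M. Babich and V. S. Buldyrev, {\it Short-wavelength diffraction theory}, Springer, 1991.

\bibitem[BGS]{BGS} G. Blum, S. Gnutzmann and U. Smilansky, {\it Nodal domains statistics: a criterion for quantum chaos}, Phys. Rev. Lett. 88 (2002), 114101.

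\bibitem[Bob]{Bob} V. Bobkov, {\it On exact Pleijel's constant for some domains}, arXiv:1802.04357.

\bibitem[BS]{BS} E. Bogomolny and C. Schmit, {\it Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. 88 (2002), 114102.

\bibitem[BHH]{BHH} V. Bonnaillie-No\"el, B. Helffer and T. Hoffmann-Ostenhof, {\it Nodal domains, spectral minimal partitions, and their relation to Aharonov--Bohm operators}, arXiv:1711.01174.

\bibitem[Bo1]{Bo1} J. Bourgain, {\it On Pleijel's nodal domain theorem}, arXiv:1308.4422.

\bibitem[Bo2]{Bo2} J. Bourgain, {\it On toral eigenfunctions and the random wave model}, Israel J. Math. 201 (2014).

\bibitem[EPT]{EPT} A. Enciso, D. Peralta-Salas and F. Torres de Lizaur, {\it High-energy eigenfunctions of the Laplacian on the torus and the sphere with nodal sets of complicated topology}, Springer Proc. Math. Stat., 2021.

\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, {\it Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).

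\bibitem[HT]{HT} A. Hassell and T. Tao, {\it Upper and lower bounds for normal derivatives of Dirichlet eigenfunctions}, Math. Res. Lett. 9 (2002).

\bibitem[He]{He} D. Henry, {\it Perturbation of the boundary in boundary-value problems of partial differential equations}, Cambridge Univ. Press, 2005.

\bibitem[Hez]{Hez} H. Hezari, {\it Quantum ergodicity and $L^p$ norms of restrictions of eigenfunctions}, Comm. Math. Phys. 357 (2018).

\bibitem[Hon]{Hon} {\it The honeycomb conjecture for minimax spectral partitions}, preprint, arXiv:2612.25114.

\bibitem[Ho]{Ho} H. Hopf, {\it Systeme symmetrischer Bilinearformen und euklidische Modelle der projektiven R\"aume}, Vierteljschr. Naturforsch. Ges. Z\"urich 85 (1940).

\bibitem[JZ]{JZ} J. Jung and S. Zelditch, {\it Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. 364 (2016).

\bibitem[La]{La} V. F. Lazutkin, {\it KAM theory and semiclassical approximations to eigenfunctions}, Springer, 1993.

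\bibitem[Le]{Le} C. L\'ena, {\it Pleijel's nodal domain theorem for Neumann and Robin eigenfunctions}, arXiv:1609.02331.

\bibitem[NS]{NS} F. Nazarov and M. Sodin, {\it On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).

\bibitem[Pl]{Pl} \AA. Pleijel, {\it Remarks on Courant's nodal line theorem}, Comm. Pure Appl. Math. 9 (1956).

\bibitem[Po]{Po} I. Polterovich, {\it Pleijel's nodal domain theorem for free membranes}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[Uh]{Uh} K. Uhlenbeck, {\it Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976).

\end{thebibliography}
\end{document}
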